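\documentclass[11pt, reqno]{amsart}

\usepackage{amsfonts, amssymb}
\usepackage{hyperref}
\usepackage{parskip}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\nm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\title[Schr\"odinger maps on curved surfaces]{Global regularity of critical
Schr\"odinger maps on curved surfaces: small energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger maps from an asymptotically conic surface into a compact
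K\"ahler manifold. If the surface has no closed geodesic, then smooth data of
small energy generate a unique global smooth solution. No symmetry is assumed,
and the metric need not be close to a flat one. The result also covers the
undamped Landau--Lifshitz equation with a variable exchange tensor. Bounds on
the commutator of the Schr\"odinger and heat flows allow the heat flow to serve
as a covariant frequency decomposition, for which bilinear estimates follow from
convexity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $g$ be a Riemannian metric and $\mu\,dx$ a smooth positive measure on $\R^2$.
Let $(N,J)$ be a compact K\"ahler manifold, isometrically embedded in $\R^m$.
This article concerns the Cauchy problem
\begin{equation}
\begin{cases}
\partial_t \phi = J(\phi) (\Delta \phi)^\top \\
\phi(0,x) = \phi_0(x)
\end{cases}
\qquad \Delta := \mu^{-1} \partial_j \mu g^{jl} \partial_l
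\label{SM}
\end{equation}
where $\phi_0 : \R^2 \to N$ and $\top$ denotes projection onto $T_\phi N$.
For $\mu = \sqrt{\det g}$ this is the Schr\"odinger map equation on the surface
$M := (\R^2, g)$. For $\mu = 1$ and $N = \Sp^2$ it is the Landau--Lifshitz
equation $\partial_t \phi = \phi \times \partial_j (g^{jl} \partial_l \phi)$ of
an inhomogeneous ferromagnet. Smooth solutions conserve
\begin{equation*}
E(\phi) := \frac12 \int_{\R^2} g^{jl}\, \partial_j \phi \cdot \partial_l \phi
\; \mu \, dx .
\end{equation*}
At small scales \eqref{SM} is modeled on the flat equation, whose scaling
preserves the energy. The problem is therefore energy-critical.

On closed surfaces, small energy prevents singularities for the harmonic map
heat flow \cite{St} and for the damped Landau--Lifshitz equation \cite{GH}. For
Schr\"odinger maps on manifolds there is a local theory
\cite{DW, SW, TZ}; see also the survey \cite{Di}. On the flat plane, small energy
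global regularity was proved under symmetry in \cite{CSU}, without symmetry for
$N = \Sp^2$ in \cite{BIKT}, and for compact K\"ahler targets in \cite{Li1}.
Extensions, still on the flat plane, appear in \cite{Sm, DS, DM}. Large solutions
can blow up \cite{MRR}. On the hyperbolic plane, stability of harmonic maps is
proved in \cite{LLOS, Li2} for perturbations that are small in norms stronger
than the energy. Whether small energy suffices for a variable metric on $\R^2$
has, to our knowledge, remained open, even for small compactly supported
perturbations of the flat metric. We answer this question for the following
metrics, provided that they have no closed geodesics.

\begin{defin}[Asymptotically conic metrics]
In polar coordinates let $g_0 = d\rho^2 + \kappa^2 \rho^2 d\theta^2$. A smooth
metric $g$ on $\R^2$ is \emph{asymptotically conic} if, for some $\kappa > 0$ and
$\eta \in (0,1)$, its Cartesian coefficients satisfy
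\begin{equation}
|\partial^n (g - g_0)(x)| \lesssim_n |x|^{-\eta - n}, \qquad |x| \geq 1, \ n \geq 0 .
\label{conic}
\end{equation}
If $\kappa \neq 1$, we also require that
$g = d\rho^2 + \rho^2 \ell(\rho^{-1}, \theta) d\theta^2$ for large $\rho$, with
$\ell$ smooth up to $\rho^{-1} = 0$.
\end{defin}

The case $\kappa = 1$ is that of long range asymptotically Euclidean metrics. The
extra requirement for $\kappa \neq 1$ is used only to quote a linear Strichartz
estimate. We assume throughout that $\log \mu$ is bounded together with all its
derivatives. For $Q \in N$ put
\begin{equation*}
H^\infty_Q := \{ f : \R^2 \to N \text{ with } f - Q \in H^n(\R^2)
\text{ for all } n \geq 0 \} .
\end{equation*}

\begin{thm}[Global regularity]
Let $g$ be asymptotically conic and without closed geodesics. There is
$\eps_0 = \eps_0(g, \mu, N) > 0$ such that, for every $Q \in N$ and every
$\phi_0 \in H^\infty_Q$ with $E_0 := E(\phi_0) \leq \eps_0^2$, problem \eqref{SM}
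has exactly one solution $\phi \in C(\R \to H^\infty_Q)$.
\label{T:Main}
\end{thm}

\begin{thm}[Spacetime bounds]
The solution in Theorem \ref{T:Main} satisfies
\begin{equation}
\sup_{t \in \R} \nm{\partial_x \phi}_{L^4([t, t+1] \times \R^2)} \leq C E_0^{1/2},
\qquad
\int_{-T}^{T} \nm{\partial_x \phi(t)}_{L^\infty}^2 \, dt \leq C_{\phi_0} e^{CT}
\label{bounds}
\end{equation}
for all $T > 0$, where $C$ depends only on $g, \mu, N$.
\label{T:Bounds}
\end{thm}

The hypothesis on geodesics is equivalent to nontrapping (Lemma \ref{L:Convex}).
It allows large curvature and conjugate points. Taking $\R^2$ as the underlying
manifold costs nothing, since on a surface with conic ends every nontrivial free
homotopy class contains a closed geodesic. We do not prove scattering or Sobolev
bounds uniform in time, and we make no claim about surfaces with closed
geodesics.

Because energy is conserved, it is enough to estimate a smooth solution on
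$I = [0,T]$ with $T \leq 1$. We may suppose that $E_0 > 0$. Extend $\phi(t)$ by
the harmonic map heat flow to $\phi(s,t,x)$, $0 \leq s \leq 1$, and set
$\psi_s := \partial_s \phi$. The field $s^{1/2} \psi_s(s)$ stands in for the part
of $\partial_x \phi$ at frequency $s^{-1/2}$. We measure it in the Strichartz
space
\begin{equation*}
S := L^\infty_t L^2_x \cap L^{12/5}_t L^{12}_x (I \times M) \subset L^4_{t,x} .
\end{equation*}

\begin{defin}[Frequency envelopes]
Fix $\delta := 1/10$. A positive function $b$ on $(0,1]$ is an \emph{envelope of
size $\eps$} if
\begin{equation*}
b(s) \leq \max(s/\sigma, \sigma/s)^\delta \, b(\sigma), \qquad
b(1) \geq \eps, \qquad
\int_0^1 b(s)^2 \frac{ds}{s} \lesssim \eps^2 .
\end{equation*}
\end{defin}

Such a function obeys $\eps s^\delta \leq b(s) \lesssim \eps$ and, for $p > \delta$,
\begin{equation}
\int_s^1 \sigma^{-p} b(\sigma) \frac{d\sigma}{\sigma} \lesssim_p s^{-p} b(s),
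\qquad
\int_0^s \sigma^{p} b(\sigma) \frac{d\sigma}{\sigma} \lesssim_p s^{p} b(s) .
\label{sum}
\end{equation}
We check in \S\ref{S:Gauge} that
\begin{equation}
c(s) := E_0^{1/2} s^\delta + \sup_{0 < \sigma \leq 1}
\min(s/\sigma, \sigma/s)^\delta \, \sigma^{1/2} \nm{\psi_s(\sigma, 0)}_{L^2_x}
\label{c}
\end{equation}
is an envelope of size $E_0^{1/2}$. Both theorems follow by a continuity argument
from the next estimate.

\begin{thm}
Let $g$ be as in Theorem \ref{T:Main} and let $\phi \in C(I \to H^\infty_Q)$ solve
\eqref{SM}. Let $\Lambda \geq 1$, $b := \Lambda c$, and
$\eps := \Lambda E_0^{1/2}$. Suppose that
\begin{equation}
s^{1/2} \nm{\psi_s(s)}_S \leq b(s), \qquad 0 < s \leq 1 .
\label{boot}
\end{equation}
If $\eps$ is small enough in terms of $g, \mu, N$, then
\begin{equation}
s^{1/2} \nm{\psi_s(s)}_S \lesssim c(s) + \eps^2 b(s), \qquad 0 < s \leq 1 .
\label{goal}
\end{equation}
\label{T:Envelope}
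\end{thm}

The starting point is the idea of Smith \cite{Sm}. The commutator
$\Psi = \partial_t \phi - J \partial_s \phi$ of the two flows vanishes at $s = 0$
and solves a heat equation with cubic source, so it is smaller than either of its
two terms. In \cite{Sm} this gain controls the electric potential. Here it also
shows that every $\psi_s(s)$ is an approximate solution of a covariant
Schr\"odinger equation. We therefore never commute a frequency projection with
the metric or with the connection. The same unknown and the same commutator
equation are used in \cite{LLOS}.

The remaining obstacle is the derivative in the magnetic term. The Galilean
spaces that recover it in \cite{BIKT, Sm} are not available on $M$. We use an
interaction Morawetz identity instead, in the form given in \cite{CGT, PV}. Such
identities were applied to flat Schr\"odinger maps by Dodson \cite{Do}, and
related bilinear schemes appear in \cite{IT, ZZ}. In covariant form the identity
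sees only the curvature of the connection, which $L^4$ bounds control. It
requires convex weights on $M \times M$ at every scale. We build these from the
curve shortening construction of \cite{BGL} and a conic cutoff in the spirit of
\cite{HTW1}.

Implicit constants depend only on $g, \mu, N$ and on the number of derivatives
involved. Integrals over $M$ are taken against $\mu\,dx$, and spacetime norms are
taken over $I \times M$. Balls, convolutions, and $|x-y|$ are Euclidean. This is
harmless, as $g$ and $\mu\,dx$ are comparable to their Euclidean counterparts.

\section{Gauge selection} \label{S:Gauge}

For a smooth map $\phi(s,t,x)$ into $N$, let $\psi_\alpha := \partial_\alpha \phi$,
$\alpha \in \{s,t,1,2\}$, and let $\psi_x$ be the one-form $\psi_j dx^j$. We write
$i$ for $J$ and $D_\alpha$ for the pullback connection on $\phi^* TN$. On tensors
it is coupled to the Levi-Civita connection $\nabla$ of $g$. The symbol $D$ alone
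denotes the spatial derivative. Since $N$ is K\"ahler, $D_\alpha$ commutes with
$i$. If $R$ is the curvature tensor of $N$, then
\begin{equation*}
D_\alpha \psi_\beta = D_\beta \psi_\alpha, \qquad
F_{\alpha\beta} := [D_\alpha, D_\beta] = R(\psi_\alpha, \psi_\beta)
\quad \text{on } \phi^* TN .
\end{equation*}
Let $-\dv_D$ be the adjoint of $D$ in $L^2(\mu\,dx)$ and let $\Delta_D := \dv_D D$.
For the trivial connection we omit the subscript. Equation \eqref{SM} reads
$\psi_t = i \dv_D \psi_x$, and the heat flow is
\begin{equation}
\psi_s = \dv_D \psi_x .
\label{HF}
\end{equation}
Set $LX := \Delta_D X + R(X, \psi_j) \psi^j$ and $\nu := \mu / \sqrt{\det g}$.
Differentiating \eqref{HF} gives
\begin{equation}
(D_s - L) \psi_s = (D_s - L) \psi_t = 0, \qquad
(D_s - L) \psi_x = (\nabla^2 \log \nu - \mathrm{Ric}_g) \psi_x .
\label{lin}
\end{equation}
We also need the parabolic averages
\begin{equation*}
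\cA_s X(t,x) := s^{-2} \int_{s/4}^s \int_{|y-x| \leq 2\sqrt{s}}
|X(\sigma, t, y)| \, dy \, d\sigma .
\end{equation*}
By Young's inequality, for $1 \leq p \leq \infty$ and
$1 \leq q \leq \tilde q \leq \infty$,
\begin{equation}
\nm{\cA_s X}_{L^p_t L^{\tilde q}_x} \lesssim s^{1/\tilde q - 1/q - 1}
\int_{s/4}^s \nm{X(\sigma)}_{L^p_t L^q_x} \, d\sigma ,
\label{avg}
\end{equation}
and the same holds at each fixed time.

The next lemma is the usual small energy theory of the heat flow; compare
\cite{St}.

\begin{lem}[The heat extension]
Let $\phi \in C(I \to H^\infty_Q)$ solve \eqref{SM} with $E_0$ small. Then $\phi$
extends to a solution of \eqref{HF} that is a smooth function of
$(s,t) \in [0,1] \times I$ with values in $H^\infty_Q$. For each $t \in I$,
\begin{gather}
\tfrac12 \nm{\psi_x(s)}_{L^2_x}^2 + \int_0^s \nm{\psi_s(\sigma)}_{L^2_x}^2 d\sigma
= E_0 , \label{energy} \\
|D^n \psi_x| + s^{1/2} |D^n \psi_s| \lesssim E_0^{1/2} s^{-(n+1)/2} .
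\label{point}
\end{gather}
Moreover, for $X \in \{\psi_x, \psi_s, \psi_t\}$,
\begin{equation}
\sup_{[s/2,s] \times B(x,\sqrt{s})} |D^n X| \lesssim s^{-n/2} \cA_s X(t,x) .
\label{interior}
\end{equation}
\label{L:Heat}
\end{lem}

\begin{proof}
In $\R^m$, \eqref{HF} is a semilinear heat equation. It is locally solvable in
$H^\infty_Q$, with smooth dependence on $t$, for as long as $\psi_x$ stays
bounded. Integration by parts gives \eqref{energy}. By \eqref{lin},
\[
(\partial_s - \Delta) |\psi_x|^2 \leq C (1 + |\psi_x|^2) |\psi_x|^2 .
\]
As long as $s^{1/2} \nm{\psi_x(s)}_{L^\infty} \leq 1$, the mean value inequality
for subsolutions and \eqref{energy} improve this bound to $C E_0^{1/2}$. By
continuity the improved bound holds, and the solution exists, up to $s = 1$.

Now rescale $[s/4,s] \times B(x, 2\sqrt{s})$ to unit size. The gradient of $\phi$
is bounded on a larger cylinder, so all derivatives of $\phi$ are bounded on this
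one. Regard sections as $\R^m$-valued functions. Each equation in \eqref{lin} is
then a linear parabolic system with scalar principal part, whose coefficients are
bounded with all derivatives. The interior estimate for such systems is
\eqref{interior}. Finally, \eqref{point} follows from \eqref{interior},
\eqref{energy}, and \eqref{HF}.
\end{proof}

By \eqref{interior} and \eqref{avg},
$\sigma \nm{\psi_s(\sigma,0)}_{L^2}^2 \lesssim
\int_{\sigma/4}^\sigma \nm{\psi_s(\sigma',0)}_{L^2}^2 d\sigma'$. Hence
\[
c(s)^2 \lesssim E_0 s^{2\delta} + \int_0^1 \min(s/\sigma, \sigma/s)^{2\delta}
\nm{\psi_s(\sigma,0)}_{L^2}^2 \, d\sigma .
\]
Integrating against $ds/s$ and using \eqref{energy} shows that $c$ is an envelope
of size $E_0^{1/2}$.

The scalar semigroup $e^{s\Delta}$ preserves positivity and contracts every
$L^q$. Its orbits also satisfy \eqref{interior}, so for $0 < s \leq 1$
\begin{equation}
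\nm{e^{s\Delta}}_{L^1 \to L^4} \lesssim s^{-3/4}, \qquad
\nm{\nabla e^{s\Delta}}_{L^q \to L^q} \lesssim s^{-1/2} .
\label{semigroup}
\end{equation}

\begin{lem}[The commutator]
Let $\Psi := \psi_t - i \psi_s$. If $E_0$ is small, then
\begin{gather}
(D_t - i \Delta_D) \psi_s = i R(\psi_s, \psi_j) \psi^j + D_s \Psi ,
\label{NLS} \\
|\Psi(s)| \lesssim \int_0^s (s/\sigma)^\delta e^{(s-\sigma)\Delta}
\big( |\psi_x|^2 |\psi_s| \big)(\sigma) \, d\sigma , \label{Psi} \\
|D_s \Psi(s)| \lesssim s^{-1} \cA_s \Psi + (\cA_s \psi_x)^2 \cA_s \psi_s .
\label{DPsi}
\end{gather}
\end{lem}

\begin{proof}
We have $D_t \psi_s = D_s \psi_t = i L \psi_s + D_s \Psi$, which is \eqref{NLS}.
By \eqref{lin} and \eqref{SM},
\begin{equation}
(D_s - L) \Psi = G := R(i\psi_s, \psi_j) \psi^j - i R(\psi_s, \psi_j) \psi^j,
\qquad \Psi|_{s=0} = 0 .
\label{Psi eq}
\end{equation}
Kato's inequality and \eqref{point} give, in the sense of distributions,
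\[
(\partial_s - \Delta) |\Psi| \leq \delta s^{-1} |\Psi| + C |\psi_x|^2 |\psi_s| .
\]
Since $\Psi$ is smooth in $s$ and vanishes at $s=0$, the function
$s^{-\delta} |\Psi|$ tends to zero in $L^2_x$ as $s \to 0$. Duhamel's formula for
this function gives \eqref{Psi}.

On $[s/2,s] \times B(x,\sqrt{s})$, \eqref{interior} and \eqref{point} give
$|D^n G| \lesssim s^{-n/2} (\cA_s \psi_x)^2 \cA_s \psi_s$, where the right side is
evaluated at $x$. The interior estimate for \eqref{Psi eq} on that cylinder
bounds $|L\Psi(s,x)|$ by the right side of \eqref{DPsi}. Since
$D_s \Psi = L\Psi + G$, this proves \eqref{DPsi}.
\end{proof}

Because the heat flow is stopped at $s = 1$, we must choose a frame there. Set
\begin{equation*}
k_r(z) := r^2 (r^2 + |z|^2)^{-3/2}, \qquad r > 0 .
\end{equation*}
A \emph{static weight} is a function $w(x) = \int k_r(x-y) \, d\omega(r,y)$, where
$\omega$ is a finite positive measure on $[1,\infty) \times \R^2$. The total mass
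of $\omega$ is called the \emph{mass} of $w$. Up to a constant, it bounds
$w + |\Delta w|$. We shall twice use the elementary inequality
\begin{equation}
\iint_{\sigma < \sigma'} (\sigma/\sigma')^{1/4} m_\sigma m_{\sigma'}
\frac{d\sigma}{\sigma} \frac{d\sigma'}{\sigma'}
\leq 4 \int m_\sigma^2 \frac{d\sigma}{\sigma} .
\label{Schur}
\end{equation}

\begin{lem}[The initial frame]
Let $f := \phi(1,0,\cdot)$. If $E_0$ is small, then $f^* TN$ has a smooth unitary
frame whose connection form satisfies $|\nabla A_x| \lesssim E_0$ and
$|A_x| \leq w$, where $w$ is a static weight of mass $O(E_0)$.
\label{L:Frame}
\end{lem}

\begin{proof}
Lemma \ref{L:Heat} gives $\nm{\partial f}_{H^n} \lesssim E_0^{1/2}$ for each $n$.
Let $\Delta_0$ be the Euclidean Laplacian and $f_\sigma := e^{\sigma \Delta_0} f$.
Then
$\nm{\partial^n f_\sigma}_{L^\infty} \lesssim E_0^{1/2} \langle \sigma \rangle^{-n/2}$
for $n \geq 1$. By the Poincar\'e inequality for the Gaussian,
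$\operatorname{dist}(f_\sigma(x), N) \lesssim \nm{\partial f}_{L^2}$. The nearest
point projection $u$ of $f_\sigma$ onto $N$ is therefore smooth in $(\sigma,x)$.

Since $f - Q \in L^2$, we have $u \to Q$ uniformly as $\sigma \to \infty$. For the
same reason $\partial_\sigma u$ and its spatial derivatives are
$O_f(\sigma^{-3/2})$. Thus a unitary basis of $T_Q N$ can be parallel transported
back from $\sigma = \infty$, giving a smooth frame with $A_x(\sigma) \to 0$. In
this frame
\[
A_j(\sigma) = - \int_\sigma^\infty R(\partial_\sigma u, \partial_j u) \, d\sigma' .
\]
The integrand is $O(E_0 \langle \sigma' \rangle^{-3/2})$, so
$|A_x(\sigma)| \lesssim E_0 \langle \sigma \rangle^{-1/2}$. The spatial derivative
of the integrand is its covariant derivative minus a commutator with $A_x$, and
so is $O(E_0 \langle \sigma' \rangle^{-2})$. This bounds $\nabla A_x(0)$.

It remains to dominate
$\int_0^\infty |\Delta_0 f_\sigma| |\partial f_\sigma| \, d\sigma$ by a static
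weight. For $\sigma \leq 1$, apply to both factors the local Sobolev inequality
$|v|^2 \lesssim k_1 * \sum_{n \leq 2} |\partial^n v|^2$. For $\sigma \geq 1$, put
$m_\sigma^2 := \sigma \, k_{\sqrt{\sigma}} * |\Delta_0 f_{\sigma/2}|^2$. The
Gaussian kernel bounds and Cauchy--Schwarz give
\[
|\Delta_0 f_\sigma| + \sigma^{1/2} |\partial \Delta_0 f_\sigma|
\lesssim \sigma^{-3/4} m_\sigma .
\]
Also
$|\partial f_\sigma| \leq \int_\sigma^\infty |\partial \Delta_0 f_{\sigma'}| d\sigma'$.
By \eqref{Schur}, the range $\sigma \geq 1$ contributes at most
$C \int_1^\infty m_\sigma^2 \, d\sigma/\sigma$. This is a static weight of mass
$C \int_1^\infty \nm{\Delta_0 f_{\sigma/2}}_{L^2}^2 d\sigma \lesssim E_0$.
\end{proof}

Note that these bounds do not involve $\nm{f - Q}_{L^2}$. We extend the frame by
parallel transport, first in $t$ along $s = 1$ and then in $s$. This is a
truncated version of Tao's caloric gauge \cite{Ta}. Sections become $\C^d$-valued
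functions, where $d = \dim_\C N$, and $D_\alpha = \partial_\alpha + A_\alpha$ with
\begin{equation}
A_s = 0, \qquad A_t|_{s=1} = 0, \qquad
A_\alpha(s) = A_\alpha(1) - \int_s^1 F_{s\alpha}(\sigma) \, d\sigma .
\label{A}
\end{equation}
Equation \eqref{NLS} becomes
\begin{equation}
(\partial_t - i\Delta) \psi_s = B + V ,
\label{gauged}
\end{equation}
whose magnetic and electric parts are
\begin{align*}
B &:= 2i \dv (A_x \psi_s), \\
V &:= (-A_t - i \dv A_x + i A^j A_j) \psi_s
+ i R(\psi_s, \psi_j) \psi^j + D_s \Psi .
\end{align*}

\section{Function spaces} \label{S:Spaces}

From now on $g$ is as in Theorem \ref{T:Main}.

\subsection{Convex weights}

\begin{lem}
There is a smooth proper function $h : M \to [0,\infty)$, with bounded
derivatives of every positive order, such that
$\nabla^2 h \geq \langle x \rangle^{-1-\eta} g$. In particular, every geodesic
tends to infinity in both directions.
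\label{L:Convex}
\end{lem}

\begin{proof}
The $g_0$-Hessian of a radial function $f$ is
$f'' d\rho^2 + \rho^{-1} f' (g_0 - d\rho^2)$. By \eqref{conic}, the Christoffel
symbols of $g$ and $g_0$ differ by $O(\rho^{-1-\eta})$. Hence
$h_\infty := \rho - \rho^{1-\eta/2}$ is increasing in $\rho$ and satisfies
$\nabla^2 h_\infty \gtrsim \rho^{-1-\eta/2} g$ for $\rho \geq \rho_0$, if $\rho_0$
is large. Composing with a convex nondecreasing function gives a convex function
$h_1$ on $M$ which vanishes for $\rho \leq \rho_0$ and differs from $h_\infty$ by
a constant for $\rho \geq 2\rho_0$.

Following \cite{BGL}, we next find a strictly convex function $h_0$ on the disc
$\Omega := \{\rho \leq 4\rho_0\}$. Grayson's theorem \cite{Gr} states that, on a
surface which is convex at infinity, an embedded closed curve moving by curvature
either shrinks to a point in finite time or subconverges to a closed geodesic.
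Thus $\partial\Omega$ shrinks to a point $p$. Its geodesic curvature is initially
positive and stays positive by the maximum principle. The curves therefore move
strictly inward and foliate $\Omega \setminus \{p\}$.

Let $f$ be minus the arrival time. Then $df \neq 0$, and $\nabla^2 f$ is positive
on $\ker df$. Choose a level $f_1$ whose curve encloses a disc $\Omega_1$ so small
that $\operatorname{dist}(\cdot,p)^2$ is strictly convex near $\Omega_1$. For
large $K$, $e^{Kf}$ is strictly convex on the compact annulus $\{f \geq f_1\}$.
Compose it with a smooth convex function vanishing exactly on
$(-\infty, e^{Kf_1}]$. The result is convex on $\Omega$ and strictly convex off
$\Omega_1$. Adding a small multiple of a cutoff of
$\operatorname{dist}(\cdot,p)^2$ gives $h_0$.

Let $\chi$ be supported in the interior of $\Omega$ and equal to one for
$\rho \leq 3\rho_0$. For large $K'$, a multiple of $K' h_1 + \chi h_0$, plus a
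constant, is the required $h$.

Along a geodesic, $h$ is convex. If it did not tend to infinity in one direction,
that half of the geodesic would stay in a compact set. Then $h''$ would have a
positive lower bound there, which is impossible.
\end{proof}

\begin{lem}[Two-point weights]
For every $r > 0$ there is a smooth function $a_r$ on $M \times M$ such that,
uniformly in $r$,
\begin{gather}
|\partial^n a_r(x,y)| \lesssim 1 + (r + |x-y|)^{1-n}, \qquad 1 \leq n \leq 4,
\label{W1} \\
\nabla^2 a_r \big( (\xi,\zeta), (\xi,\zeta) \big)
\geq k_r(x-y) \big( C^{-1} |\xi|^2 - C |\zeta|^2 \big)
\label{W2}
\end{gather}
for $\xi \in T_x M$ and $\zeta \in T_y M$.
\label{L:Weights}
\end{lem}

\begin{proof}
Put $e := (r^2 + |x-y|^2)^{1/2}$ and $\varrho := (r^2 + |x|^2 + |y|^2)^{1/2}$. The
Euclidean Hessian of $e$ in $(x,y)$ is at least $k_r(x-y) |\xi - \zeta|^2$, and so
obeys \eqref{W2}. We need a counterpart of $e$ for the metric $g_0$.

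Fix a cutoff $\chi$ with values in $[0,1]$, equal to one on $[0,1]$ and to zero on
$[2,\infty)$. Let $\gamma > 0$ be small. Where $e \leq 2\gamma\varrho$, we have
$|x| \sim |y| \sim \varrho$, and $x,y$ lie in a narrow sector on which $g_0$ is
isometric to a Euclidean sector. With $d_0$ the $g_0$-distance, define
\[
\tilde e := \chi\big( e / (\gamma\varrho) \big) \big( r^2 + d_0(x,y)^2 \big)^{1/2},
\qquad a^0 := \tilde e + K_1 \varrho .
\]
Regard $r$ as a fifth variable. For $x,y \neq 0$, the metric
$\mathbf g := dr^2 + g_0 + g_0$ is a cone with radial function $\varrho$. Hence
$\nabla_{\mathbf g}^2 \varrho = \varrho^{-1} (\mathbf g - d\varrho^2)$.

The function $\tilde e$ is homogeneous of degree one, so its $\mathbf g$-Hessian
annihilates the radial vector. Where $e \geq \gamma\varrho$, that Hessian is also
$O(\varrho^{-1})$. For large $K_1$ it follows that
$\nabla_{\mathbf g}^2 a^0 \geq \nabla_{\mathbf g}^2 \varrho$ in this region. On
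vectors with no $r$ component, the last form is at least
$r^2 \varrho^{-3} \mathbf g$, and here $r^2 \varrho^{-3} \sim k_r(x-y)$.
Where $e < \gamma\varrho$, we use the Euclidean computation in flat coordinates,
together with $d_0 \sim |x-y|$ and the convexity of $\varrho$. Thus, for fixed
$r$, the function $a^0$ satisfies \eqref{W2} with the Hessian of $g_0 + g_0$. By
homogeneity we also have
\[
|\partial^n a^0| \lesssim e^{1-n} \ (n \geq 1), \qquad
|\partial_x a^0| \lesssim |x| / \varrho, \qquad
|\partial_y a^0| \lesssim |y| / \varrho .
\]

Now set
\[
a_r := \chi(\varrho) e + (1 - \chi(\varrho)) a^0 + K_2 \big( h(x) + h(y) \big) .
\]
This satisfies \eqref{W1}. In the Hessian, the terms containing a derivative of
$\chi(\varrho)$ are bounded and supported in $|x|, |y| \leq 2$. So are the
Christoffel terms of $\chi(\varrho) e$. On $\varrho \geq 1$, replacing $g_0$ by $g$
changes the $xx$ block of the Hessian of $a^0$ by
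$(\Gamma_{g_0} - \Gamma_g)(x) \, \partial_x a^0$. This is $O(|x|^{-1-\eta})$ for
$|x| \geq 1$. It is $O(1)$ for $|x| \leq 1$, because
$\Gamma_{g_0} = O(|x|^{-1})$. The $yy$ block is similar, and the mixed block is
unchanged. All errors are thus bounded by
\[
C \langle x \rangle^{-1-\eta} |\xi|^2 + C \langle y \rangle^{-1-\eta} |\zeta|^2 ,
\]
and Lemma \ref{L:Convex} absorbs them when $K_2$ is large. This proves \eqref{W2}
for $x, y \neq 0$, and by continuity everywhere.
\end{proof}

\subsection{Definitions and linear estimates}

Forcing terms are measured in
\[
\cN := L^1_t L^2_x + L^{4/3}_{t,x} + L^{12/7}_t L^{12/11}_x ,
\]
so that $\iint |f| |X| \lesssim \nm{f}_{\cN} \nm{X}_S$.

\begin{prop}[Strichartz estimate]
For $t_0 \in I$ and $v \in C^1(I \to H^2)$,
\begin{equation*}
\nm{v}_S \lesssim \nm{v(t_0)}_{L^2_x} + \nm{(\partial_t - i\Delta) v}_{\cN} .
\end{equation*}
\label{P:Strichartz}
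\end{prop}

\begin{proof}
By Lemma \ref{L:Convex}, $g$ is nontrapping. For such metrics the
Laplace--Beltrami operator satisfies
\[
\nm{e^{it\Delta_g} v_0}_{L^p([0,1]; L^q)} \lesssim \nm{v_0}_{L^2}, \qquad
\tfrac1p + \tfrac1q = \tfrac12, \quad p > 2 .
\]
This is \cite[Theorem 2]{BT} when $\kappa = 1$ and the main theorem of \cite{HTW2}
otherwise. The operator $\nu^{1/2} \Delta \nu^{-1/2}$ differs from $\Delta_g$ by a
bounded real potential, so Duhamel's formula gives the same bound for
$e^{it\Delta}$. Duality and the Christ--Kiselev lemma \cite{CK} give the
inhomogeneous estimate.
\end{proof}

\begin{defin}[Waves]
Let $\lambda \geq 1$ and $\alpha > 0$. Let $X$ be a section of a Hermitian bundle
over $I \times M$ with unitary connection $D$ and curvature $F$. Assume that $X$,
$D_t X$, and all their spatial covariant derivatives are continuous and lie in
$L^\infty_t L^2_x$. We call $X$ a \emph{$(\lambda,\alpha)$-wave} if
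\begin{gather*}
\nm{X}_S + \lambda^{-1} \nm{DX}_S + \nm{(D_t - i\Delta_D) X}_{\cN} \leq \alpha, \\
\nm{F_{12}}_{L^2_{t,x}} + \lambda^{-1} \nm{F_{tx}}_{L^2_{t,x}} \leq 1 .
\end{gather*}
\end{defin}

\subsection{Bilinear estimates}

\begin{prop}
Let $X$ be a $(\lambda,\alpha)$-wave. If $0 < r \leq 1$ and $Y$ is an
$(r^{-1},\beta)$-wave, possibly in another bundle, then
\begin{equation}
\int_I \int_M \big( k_r * |Y|^2 \big) |DX|^2 \lesssim \lambda \alpha^2 \beta^2 .
\label{bilinear}
\end{equation}
If $w$ is a static weight of mass $\beta^2$, then
\begin{equation}
\int_I \int_M w \, |DX|^2 \lesssim \lambda \alpha^2 \beta^2 .
\label{static}
\end{equation}
\label{P:Bilinear}
\end{prop}

\begin{proof}
Let $D_t Z = i\Delta_D Z + f$ on $M$ or on $M \times M$. Write
$\ip{\cdot}{\cdot}$ for the real part of the Hermitian product. Then
\[
\partial_t \ip{D_j Z}{iZ} = \partial_j \ip{D_t Z}{iZ} - 2 \ip{D_t Z}{iD_j Z}
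+ \ip{F_{tj} Z}{iZ} .
\]
Multiply by $\nabla^j a$, insert the equation, and integrate by parts. We use
\[
\ip{\Delta_D Z}{Z} = \tfrac12 \Delta |Z|^2 - |DZ|^2, \qquad
2 \ip{D^l Z}{D_l D_j Z} = \partial_j |DZ|^2 + 2 \ip{D^l Z}{F_{lj} Z} .
\]
The terms $\partial_j |DZ|^2$ cancel, and we obtain
\begin{equation}
\begin{split}
\frac{d}{dt} \int \nabla^j a \, \ip{D_j Z}{iZ}
&= \int 2 \nabla^j \nabla^l a \, \ip{D_j Z}{D_l Z} - \tfrac12 (\Delta^2 a) |Z|^2 \\
&\quad - \int (\Delta a) \ip{f}{iZ} + 2 \nabla^j a \, \ip{f}{iD_j Z} \\
&\quad + \int \nabla^j a \big( \ip{F_{tj} Z}{iZ} + 2 \ip{D^l Z}{F_{lj} Z} \big) ,
\end{split}
\label{Morawetz}
\end{equation}
where each integral sign applies to its whole line.

Since $\nm{k_r}_{L^1} \sim r$, Young's inequality gives
\begin{equation}
\int_I \int_M \big( k_r * |X_1|^2 \big) |X_2|^2
\lesssim r \nm{X_1}_{L^4_{t,x}}^2 \nm{X_2}_{L^4_{t,x}}^2 .
\label{Young}
\end{equation}
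This proves \eqref{bilinear} when $\lambda \leq r^{-1}$.

Suppose that $\lambda > r^{-1}$. Apply \eqref{Morawetz} on $M \times M$ with
$a = a_r$ and $Z = X(t,x) \otimes_\C Y(t,y)$, and integrate over $I$. If $f_X, f_Y$
are the forcing terms of $X, Y$, then $f = f_X \otimes Y + X \otimes f_Y$. The
mixed $xy$ components of the curvature vanish. By \eqref{W1},
\[
|\nabla a| \lesssim 1, \qquad |\Delta a| \lesssim r^{-1}, \qquad
|\Delta^2 a| \lesssim 1 + r^{-2} k_r(x-y) .
\]
The boundary terms are $O(\lambda \alpha^2 \beta^2)$. By \eqref{Young} and
$T \leq 1$, the term with $\Delta^2 a$ is $O(r^{-1} \alpha^2 \beta^2)$. The second
line of \eqref{Morawetz} contributes at most a constant times
\[
\int_I \iint \big( |f_X| |Y| + |X| |f_Y| \big)
\big( r^{-1} |X| |Y| + |DX| |Y| + |X| |DY| \big) \lesssim \lambda \alpha^2 \beta^2 .
\]
Here we pair $\cN$ with $S$ in the variable that carries the forcing, and use
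$L^\infty_t L^2_x$ twice in the other variable. The curvature $F^X$ of the first
bundle contributes at most a constant times
\[
\nm{Y}_{L^\infty_t L^2_x}^2 \big( \nm{F^X_{tx}}_{L^2_{t,x}} \nm{X}_{L^4_{t,x}}^2
+ \nm{F^X_{12}}_{L^2_{t,x}} \nm{X}_{L^4_{t,x}} \nm{DX}_{L^4_{t,x}} \big)
\lesssim \lambda \alpha^2 \beta^2 .
\]
That of the second bundle likewise contributes $O(r^{-1} \alpha^2 \beta^2)$.

Finally, apply \eqref{W2} to each real component of $DZ$. The Hessian term is at
least
\[
2 k_r(x-y) \big( C^{-1} |DX|^2 |Y|^2 - C |X|^2 |DY|^2 \big) .
\]
By \eqref{Young}, the negative part integrates to $O(r^{-1} \alpha^2 \beta^2)$.
This proves \eqref{bilinear}.

For \eqref{static}, take $Z = X$ and $a = a_r(\cdot,y)$ with $r \geq 1$ and $y$
fixed. The derivatives of $a$ of orders one to four are uniformly bounded, and
$\nabla^2 a \gtrsim k_r(\cdot - y) g$. The same estimates give
$\iint k_r(x-y) |DX|^2 \lesssim \lambda \alpha^2$. Now integrate in $(r,y)$.
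\end{proof}

\section{Bounds along the heat flow} \label{S:Heat}

In this section and the next two we assume the hypotheses of Theorem
\ref{T:Envelope}. Thus $b$ is an envelope of size $\eps \geq E_0^{1/2}$.

\begin{lem}
For $0 < s \leq 1$,
\begin{align}
\nm{D^n \psi_s(s)}_S &\lesssim s^{-(n+1)/2} b(s), \label{H1} \\
\nm{\psi_x(s)}_{L^\infty_{t,x}} + \nm{D\psi_x(s)}_{L^4_{t,x}}
&\lesssim s^{-1/2} b(s), \label{H2} \\
\nm{\psi_x(s)}_{L^4_{t,x}} &\lesssim \eps . \label{H3}
\end{align}
\end{lem}

\begin{proof}
From \eqref{boot}, \eqref{interior}, and \eqref{avg} we get \eqref{H1}, and also
$\nm{D\psi_s}_{L^\infty_{t,x}} \lesssim s^{-3/2} b(s)$. At $s = 1$, \eqref{H2} and
\eqref{H3} follow from Lemma \ref{L:Heat} and $T \leq 1$. Next,
\[
D_s \psi_x = D\psi_s, \qquad
|D_s D\psi_x| \lesssim |D^2 \psi_s| + |\psi_x|^2 |\psi_s|
\lesssim |D^2 \psi_s| + s^{-1} |\psi_s| .
\]
Integrating from $s$ to $1$ and using \eqref{sum} proves \eqref{H2}. An
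integration by parts then gives
\[
\Big| \frac{d}{ds} \nm{\psi_x}_{L^4_{t,x}}^4 \Big|
= 4 \Big| \iint \ip{\dv_D (|\psi_x|^2 \psi_x)}{\psi_s} \Big|
\lesssim \nm{\psi_x}_{L^4_{t,x}}^2 \frac{b(s)^2}{s} .
\]
Since $\int_0^1 b^2 \, ds/s \lesssim \eps^2$, we obtain \eqref{H3}.
\end{proof}

We can now quantify the gain in the commutator.

\begin{lem}
For $0 < s \leq 1$,
\begin{equation}
s^{-1} \nm{\Psi(s)}_{L^{4/3}_{t,x}} + \nm{D_s \Psi(s)}_{L^{4/3}_{t,x}}
+ \nm{\Psi(s)}_{L^4_{t,x}} \lesssim \eps^2 s^{-1/2} b(s) .
\label{Comm}
\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{L:Heat} gives $\nm{\psi_x}_{L^\infty_t L^2_x} \lesssim \eps$ and
$\nm{\psi_x(\sigma)}_{L^\infty_t L^4_x} \lesssim \eps \sigma^{-1/4}$. Together with
\eqref{H1} and \eqref{H3}, this yields at heat time $\sigma$
\[
\nm{\, |\psi_x|^2 |\psi_s| \,}_{L^{4/3}_{t,x}} \lesssim \eps^2 \sigma^{-1/2} b(\sigma),
\qquad
\nm{\, |\psi_x|^2 |\psi_s| \,}_{L^4_t L^1_x} \lesssim \eps^2 \sigma^{-3/4} b(\sigma) .
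\]
The first bound, \eqref{Psi}, and \eqref{sum} control $\Psi$ in $L^{4/3}_{t,x}$.
The second bound and \eqref{semigroup} give
\[
\nm{\Psi(s)}_{L^4_{t,x}} \lesssim \eps^2 b(s) \int_0^s (s/\sigma)^{2\delta}
(s-\sigma)^{-3/4} \sigma^{-3/4} d\sigma \lesssim \eps^2 s^{-1/2} b(s) ,
\]
because $2\delta < 1/4$. The bound on $D_s \Psi$ follows from \eqref{DPsi} and
\eqref{avg}.
\end{proof}

\begin{cor}
For $0 < s \leq 1$,
\begin{equation}
\nm{\psi_t(s)}_{L^4_{t,x}} \lesssim s^{-1/2} b(s), \qquad
\nm{(D_t - i\Delta_D) \psi_s(s)}_{L^{4/3}_{t,x}} \lesssim \eps^2 s^{-1/2} b(s) .
\label{H4}
\end{equation}
If $\sigma/4 \leq s \leq \sigma \leq 1$, then $\psi_s(s)$ is a
$(\sigma^{-1/2}, C\sigma^{-1/2} b(\sigma))$-wave.
\label{C:Wave}
\end{cor}

\begin{proof}
For \eqref{H4}, use $\psi_t = i\psi_s + \Psi$ and \eqref{NLS} with the two
preceding lemmas. Since $F_{\alpha\beta} = R(\psi_\alpha, \psi_\beta)$, we also
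have $\nm{F_{12}}_{L^2_{t,x}} + s^{1/2} \nm{F_{tx}}_{L^2_{t,x}} \lesssim \eps^2$.
\end{proof}

\begin{lem}
There is a static weight $w_*$ of mass $O(\eps^2)$ such that
\begin{equation}
|A_x(1,t,x)| + |\psi_x(1,t,x)|^2 \leq w_*(x) \qquad \text{on } I \times M .
\label{low}
\end{equation}
Moreover, for $0 < s \leq 1$,
\begin{equation}
s^{1/2} |A_x(s)| + s |\nabla A_x(s)| \lesssim \eps^2 .
\label{A point}
\end{equation}
\end{lem}

\begin{proof}
At $s = 1$ we have $\partial_t A_x = F_{tx}$ and $D_t \psi_x = D\psi_t$. There
\eqref{interior} gives
\[
|\psi_x|^2 + \big| \partial_t |\psi_x|^2 \big| + |F_{tx}| + |DF_{tx}|
\lesssim k_1 * \int_{1/4}^1 \big( |\psi_x|^2 + |\psi_t|^2 \big)(\sigma) \, d\sigma ,
\]
and for the first term on the left $\psi_t$ is not needed. Interpolation in
\eqref{Comm} shows that $\nm{\psi_t(\sigma)}_{L^2_{t,x}} \lesssim \eps$ for
$\sigma \geq 1/4$. The integral over $I$ of the right side is therefore a static
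weight of mass $O(\eps^2)$. Integrating from $t = 0$ and using Lemma
\ref{L:Frame} proves \eqref{low}.

In the frame, $\nabla F = DF - [A_x, F]$. The same integration thus proves
\eqref{A point} at $s = 1$. For $s < 1$ use \eqref{A}. By \eqref{point},
$|F_{sx}| \lesssim \eps^2 s^{-3/2}$, which bounds $A_x$. It follows that
$|\nabla F_{sx}| \lesssim \eps^2 s^{-2}$, which bounds $\nabla A_x$.
\end{proof}

For $0 < \sigma \leq 1$ define the moving weights
\begin{equation*}
w_\sigma(t) := k_{\sqrt{\sigma}} * \int_{\sigma/4}^\sigma |\psi_s(\sigma',t)|^2 d\sigma' .
\end{equation*}
By \eqref{interior} and Cauchy--Schwarz,
\begin{equation}
|\psi_s(\sigma)| + \sigma^{1/2} |D\psi_s(\sigma)| \lesssim \sigma^{-3/4} w_\sigma^{1/2} .
\label{dom1}
\end{equation}
Integrating $D_s \psi_x = D\psi_s$ and using \eqref{low}, we deduce that
\begin{equation}
|\psi_x(\sigma)| \lesssim w_*^{1/2} + \int_\sigma^1 (\sigma')^{-1/4}
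w_{\sigma'}^{1/2} \frac{d\sigma'}{\sigma'} .
\label{dom2}
\end{equation}
By Proposition \ref{P:Bilinear} and Corollary \ref{C:Wave}, every
$(\lambda,\alpha)$-wave $X$ satisfies
\begin{equation}
\iint w_\sigma |DX|^2 \lesssim \lambda \alpha^2 b(\sigma)^2, \qquad
\iint w_* |DX|^2 \lesssim \lambda \alpha^2 \eps^2 .
\label{smoothing}
\end{equation}
These bounds control only $DX$. When $X = \psi_s$, the heat equation recovers $X$
itself.

\begin{lem}
For $0 < s \leq \sigma \leq 1$,
\begin{equation}
\iint w_\sigma \big( |\psi_s(s)|^2 + s |D\psi_s(s)|^2 \big)
\lesssim s^{-1/2} b(s)^2 b(\sigma)^2 .
\label{weighted}
\end{equation}
The same holds for $0 < s \leq 1$ with $w_*$ and $\eps$ in place of $w_\sigma$ and
$b(\sigma)$.
\label{L:Weighted}
\end{lem}

\begin{proof}
The bound on $D\psi_s$ is \eqref{smoothing}. Set
$P(s) := \iint w_\sigma |\psi_s(s)|^2$. By \eqref{lin} and \eqref{point},
\[
\partial_s |\psi_s|^2 \geq \Delta |\psi_s|^2 - 2 |D\psi_s|^2 - \delta s^{-1} |\psi_s|^2 .
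\]
We have $|\Delta w_\sigma| \lesssim \sigma^{-1} w_\sigma$ and
$\nm{w_\sigma}_{L^2_{t,x}} \lesssim \sigma^{1/2} b(\sigma)^2$. Hence
$P(\sigma) \lesssim \sigma^{-1/2} b(\sigma)^4$, and for $s \leq \sigma$
\[
- s^{-\delta} (s^\delta P)' \leq \iint \big( 2 w_\sigma |D\psi_s|^2
+ |\Delta w_\sigma| |\psi_s|^2 \big) \lesssim s^{-3/2} b(s)^2 b(\sigma)^2 .
\]
Integrate from $s$ to $\sigma$. Since $3\delta < 1/2$, the slow variation of $b$
gives \eqref{weighted}. For $w_*$, argue in the same way from $\sigma = 1$, using
$w_* + |\Delta w_*| \lesssim \eps^2$ and the $L^\infty_t L^2_x$ bound on $\psi_s$.
\end{proof}

\section{The electric potential}

\begin{prop}
For $0 < s \leq 1$ we have $\nm{V(s)}_{\cN} \lesssim \eps^2 s^{-1/2} b(s)$.
\label{P:Electric}
\end{prop}

\begin{proof}
The cubic term and $D_s \Psi$ are covered by \eqref{NLS} and \eqref{H4}.
Multiplication by a function in $L^2_{t,x} + L^\infty_{t,x}$ maps $S$ to $\cN$. It
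is therefore enough to show that $A_t$, $|A_x|^2$, and $\dv A_x$ are $O(\eps^2)$
in that sum space. Their values at $s = 1$ are $O(\eps^2)$ in $L^\infty_{t,x}$, by
\eqref{A} and \eqref{A point}.

\textbf{The term $A_t$.} By \eqref{A}, \eqref{H1}, and \eqref{H4},
\[
\nm{A_t(s)}_{L^2_{t,x}} \lesssim \int_s^1 \nm{\psi_s}_{L^4_{t,x}}
\nm{\psi_t}_{L^4_{t,x}} d\sigma \lesssim \int_0^1 b(\sigma)^2 \frac{d\sigma}{\sigma}
\lesssim \eps^2 .
\]

\textbf{The term $|A_x|^2$.} Similarly, by \eqref{H2},
\[
\nm{A_x(s) - A_x(1)}_{L^4_{t,x}} \lesssim \int_s^1 \nm{\psi_s}_{L^4_{t,x}}
\nm{\psi_x}_{L^\infty_{t,x}} d\sigma \lesssim \eps^2 .
\]

\textbf{The term $\dv A_x$.} At heat time $\sigma$, put
$Z := |D\psi_s| + \sigma^{-1/2} |\psi_s|$. From \eqref{point} and \eqref{A point},
\[
|\dv F_{sx}| \lesssim |\psi_s| |D\psi_x| + Z |\psi_x| .
\]
By \eqref{H1} and \eqref{H2}, the first product is $O(\sigma^{-1} b(\sigma)^2)$ in
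$L^2_{t,x}$. For the second, \eqref{dom2}, Lemma \ref{L:Weighted}, and \eqref{sum}
give
\[
\nm{Z \psi_x}_{L^2_{t,x}} \lesssim \sigma^{-3/4} b(\sigma)
\Big( \eps + \int_\sigma^1 (\sigma')^{-1/4} b(\sigma') \frac{d\sigma'}{\sigma'} \Big)
\lesssim \sigma^{-1} b(\sigma)^2 .
\]
Integration in $\sigma$ shows that
$\nm{\dv A_x(s) - \dv A_x(1)}_{L^2_{t,x}} \lesssim \eps^2$.
\end{proof}

\section{The magnetic potential}

We do not place $B$ in $\cN$. Instead we test it against waves, so that each of
the two factors absorbs half of the derivative.

\begin{prop}
Let $0 < s \leq 1$, and let $v$ be an $(s^{-1/2},\alpha)$-wave for the trivial
connection on $\C^d$. Then
\[
\Big| \iint \ip{B(s)}{v} \Big| \lesssim \alpha \eps^2 s^{-1/2} b(s) .
\]
\label{P:Magnetic}
\end{prop}

\begin{proof}
Insert \eqref{low}, \eqref{dom1}, and \eqref{dom2} into \eqref{A}. This gives
\[
|A_x(s)| \lesssim w_* + \int_s^1 \sigma^{1/4} w_\sigma^{1/2}
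\Big( w_*^{1/2} + \int_\sigma^1 (\sigma')^{-1/4} w_{\sigma'}^{1/2}
\frac{d\sigma'}{\sigma'} \Big) \frac{d\sigma}{\sigma} .
\]
By Cauchy--Schwarz and \eqref{Schur},
\[
|A_x(s)| \lesssim W := w_* + \int_s^1 w_\sigma \frac{d\sigma}{\sigma} .
\]
Integrating Lemma \ref{L:Weighted} and \eqref{smoothing} against $d\sigma/\sigma$,
we find
\[
\iint W |\psi_s(s)|^2 \lesssim \eps^2 s^{-1/2} b(s)^2, \qquad
\iint W |\nabla v|^2 \lesssim \eps^2 s^{-1/2} \alpha^2 .
\]
Since $\iint \ip{B}{v} = -2 \iint \ip{iA^j \psi_s}{\partial_j v}$, one more
application of Cauchy--Schwarz completes the proof.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:Envelope}]
Fix $s \in (0,1/2]$. Let $H \in C_c^\infty(I \times M; \C^d)$ have norm at most
one in $L^1_t L^2_x$ or in $L^{12/7}_t L^{12/11}_x$. Solve
$(\partial_t - i\Delta) \tilde v = H$ with $\tilde v(T) = 0$, and put
$v := e^{s\Delta} \tilde v$. By Proposition \ref{P:Strichartz} and
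\eqref{semigroup}, $v$ is an $(s^{-1/2}, C)$-wave for the trivial connection.
Pairing \eqref{gauged} with $v$ gives
\[
- \iint \ip{e^{s\Delta} \psi_s(s)}{H}
= \int_M \ip{\psi_s(s,0)}{v(0)} + \iint \ip{B(s) + V(s)}{v} .
\]
Apply \eqref{c} and Propositions \ref{P:Electric} and \ref{P:Magnetic}, and take
the supremum over $H$. The result is
\begin{equation}
s^{1/2} \nm{e^{s\Delta} \psi_s(s)}_S \lesssim c(s) + \eps^2 b(s) .
\label{almost}
\end{equation}

To remove $e^{s\Delta}$, write the heat equation for $\psi_s$ in the frame as
$(\partial_s - \Delta) \psi_s = U$. By \eqref{point} and \eqref{A point},
\[
|U(\sigma)| \lesssim \eps^2 \big( \sigma^{-1/2} |D\psi_s| + \sigma^{-1} |\psi_s| \big) .
\]
Duhamel's formula on $[s,2s]$ and \eqref{H1} now give
\[
\nm{\psi_s(2s) - e^{s\Delta} \psi_s(s)}_S \lesssim \eps^2 s^{-1/2} b(s) .
\]
Together with \eqref{almost}, this is \eqref{goal} at heat time $2s$.
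\end{proof}

We need the local theory in the following form. The argument is that of
\cite{DW}, adapted to our domains.

\begin{prop}
Each $\phi_0 \in H^\infty_Q$ generates a unique maximal solution
$\phi \in C([0,T_+) \to H^\infty_Q)$ of \eqref{SM}. If $T_+ < \infty$, then
$\int_0^{T_+} \nm{\partial_x \phi}_{L^\infty}^2 dt = \infty$.
\label{P:Local}
\end{prop}

\begin{proof}
For $n \geq 2$ let $\cE_n := \sum_{j \leq n} \nm{D^j \psi_x}_{L^2}^2$. Commute
$D^n$ through $D_t \psi_x = iD \dv_D \psi_x$. Then $(D_t - i\Delta_D) D^n \psi_x$
is a sum, with bounded coefficients, of terms $D^j \psi_x$ with $j \leq n$ and of
products
\[
D^{j_1} \psi_x \cdots D^{j_l} \psi_x, \qquad l \geq 3, \quad
j := j_1 + \dots + j_l \leq n + 3 - l .
\]
The Gagliardo--Nirenberg inequalities for sections have constants independent of
the connection. They bound the $L^2$ norm of such a product by
$\nm{\psi_x}_{L^\infty}^{l-1} \nm{D^j \psi_x}_{L^2}$. They also give
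\[
\nm{\psi_x}_{L^\infty} \lesssim E_0^{1/2} (\cE_n / E_0)^{1/(2n)}, \qquad
\nm{D^j \psi_x}_{L^2} \lesssim E_0^{1/2} (\cE_n / E_0)^{j/(2n)} .
\]
Use the first of these on $l - 3$ of the factors $\nm{\psi_x}_{L^\infty}$. We
obtain
\begin{equation}
\frac{d}{dt} \cE_n \leq C_{n,E_0} \big( 1 + \nm{\psi_x}_{L^\infty}^2 \big) \cE_n,
\qquad \frac{d}{dt} \nm{\phi - Q}_{L^2} \lesssim \cE_2^{1/2} .
\label{higher}
\end{equation}
These quantities control all Sobolev norms of $\phi - Q$. They remain bounded for
a time depending only on an upper bound for $\cE_2(0)$.

Solutions of \eqref{SM} are the $\vartheta$-independent Schrödinger maps on
$\R^2 \times \Sp^1$ with metric $g + \nu^2 d\vartheta^2$. On a complete manifold
of bounded Ricci curvature, Schr\"odinger maps into $N$ that are bounded in
$W^{2,2} \cap \dot W^{1,\infty} \cap \dot W^{2,\infty}$ are determined by their
data \cite[Theorem 1.1]{SW}. This gives uniqueness.

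On a closed manifold, smooth data generate a smooth solution, which persists
while its Sobolev norms stay bounded \cite{DW}. Approximate $\phi_0$ in
$H^\infty_Q$ by maps equal to $Q$ outside $B(0,K)$. Transplant them to the torus
$(\R / 8K\mathbb Z)^2$, keeping $g, \mu$ on $B(0,2K)$ and making them Euclidean
outside $B(0,3K)$. Apply \cite{DW} to the corresponding warped product. By
uniqueness the solutions are independent of $\vartheta$, and they satisfy
\eqref{higher} uniformly in $K$. As $K \to \infty$, a subsequence converges
locally smoothly to a solution of \eqref{SM}. It is bounded in every $H^n$, and
the equation makes it continuous in every $H^n$. Its lifespan is bounded below in
terms of $\cE_2(0)$, so \eqref{higher} also gives the continuation criterion.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T:Main} and \ref{T:Bounds}]
For $0 < T \leq 1$ with $T < T_+$, let
\[
\Lambda(T) := \sup_{0 < s \leq 1} c(s)^{-1} s^{1/2} \nm{\psi_s(s)}_{S([0,T])} .
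\]
The factor $c(s)^{-1} s^{1/2}$ is bounded, and $\psi_s$ is smooth in $(s,t)$ with
values in every $H^n$. Hence $\Lambda(T)$ is continuous and $\Lambda(0+) \leq 1$.
Let $C_0 \geq 1$ be the constant in \eqref{goal}. If $E_0$ is small enough,
Theorem \ref{T:Envelope} with $\Lambda = 4C_0$ shows that
\[
\Lambda(T) \leq 4C_0 \implies \Lambda(T) \leq C_0 \big( 1 + (4C_0)^3 E_0 \big) \leq 2C_0 .
\]
Therefore $\Lambda(T) \leq 2C_0$ for all such $T$. Letting $s \to 0$ in
\eqref{H3} gives $\nm{\partial_x \phi}_{L^4(I \times M)} \lesssim E_0^{1/2}$.

Next set
\[
\Theta(t) := E_0^{1/2} + \sup_{0 < s \leq 1} s^{1/2 - \delta} \nm{\psi_s(s,t)}_{L^2_x} ,
\]
which is finite for smooth solutions. By \eqref{c}, $c(s) \leq s^\delta \Theta(0)$.
Thus $\sup_I \Theta \lesssim \Theta(0)$. By \eqref{interior} and \eqref{avg},
\[
\nm{D\psi_s(s)}_{L^{12/5}_t L^\infty_x} \lesssim s^{\delta - 1 - 1/12} \Theta(0) .
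\]
This is integrable on $(0,1]$, since $\delta > 1/12$. Integrating
$D_s \psi_x = D\psi_s$ from $s=0$ to $s=1$ and using \eqref{point}, we conclude
that
\[
\nm{\partial_x \phi}_{L^2_t L^\infty_x (I \times M)} \lesssim \Theta(0) .
\]

The only smallness used is that of the conserved energy. We may therefore repeat
the argument on consecutive unit intervals, obtaining
\[
\int_0^T \nm{\partial_x \phi}_{L^\infty}^2 dt \leq C e^{CT} \Theta(0)^2,
\qquad T < T_+ .
\]
Proposition \ref{P:Local} forces $T_+ = \infty$. Negative times are treated by
replacing $J$ with $-J$. Since the estimates may be started at any time, both
bounds in \eqref{bounds} follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BIKT} I. Bejenaru, A. D. Ionescu, C. E. Kenig, and D. Tataru,
\emph{Global Schr\"odinger maps in dimensions $d \geq 2$: small data in the
critical Sobolev spaces}, Ann. of Math. \textbf{173} (2011), 1443--1506.

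\bibitem{BGL} S. Betelu, R. Gulliver, and W. Littman, \emph{Boundary control of
PDEs via curvature flows: the view from the boundary, II}, Appl. Math. Optim.
\textbf{46} (2002), 167--178.

\bibitem{BT} J.-M. Bouclet and N. Tzvetkov, \emph{Strichartz estimates for long
range perturbations}, Amer. J. Math. \textbf{129} (2007), 1565--1609.

\bibitem{CSU} N.-H. Chang, J. Shatah, and K. Uhlenbeck, \emph{Schr\"odinger
maps}, Comm. Pure Appl. Math. \textbf{53} (2000), 590--602.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to
filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{CGT} J. Colliander, M. Grillakis, and N. Tzirakis, \emph{Tensor products
and correlation estimates with applications to nonlinear Schr\"odinger
equations}, Comm. Pure Appl. Math. \textbf{62} (2009), 920--968.

\bibitem{Di} W. Ding, \emph{On the Schr\"odinger flows}, Proceedings of the ICM
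(Beijing, 2002), vol. II, arXiv:math/0304263.

\bibitem{DW} W. Ding and Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler
manifolds}, Sci. China Ser. A \textbf{44} (2001), 1446--1464.

\bibitem{Do} B. Dodson, \emph{Bilinear Strichartz estimates for the Schr\"odinger
map problem}, arXiv preprint, 2012.

\bibitem{DM} B. Dodson and J. L. Marzuola, \emph{Schr\"odinger maps to a K\"ahler
manifold in two dimensions}, arXiv:2512.19559.

\bibitem{DS} B. Dodson and P. Smith, \emph{A controlling norm for energy-critical
Schr\"odinger maps}, Trans. Amer. Math. Soc. \textbf{367} (2015), 7193--7220.

\bibitem{Gr} M. Grayson, \emph{Shortening embedded curves}, Ann. of Math.
\textbf{129} (1989), 71--111.

\bibitem{GH} B. Guo and M.-C. Hong, \emph{The Landau--Lifshitz equation of the
ferromagnetic spin chain and harmonic maps}, Calc. Var. Partial Differential
Equations \textbf{1} (1993), 311--334.

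\bibitem{HTW1} A. Hassell, T. Tao, and J. Wunsch, \emph{A Strichartz inequality
for the Schr\"odinger equation on nontrapping asymptotically conic manifolds},
Comm. Partial Differential Equations \textbf{30} (2005), 157--205.

\bibitem{HTW2} A. Hassell, T. Tao, and J. Wunsch, \emph{Sharp Strichartz
estimates on nontrapping asymptotically conic manifolds}, Amer. J. Math.
\textbf{128} (2006), 963--1024.

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for cubic quasilinear
Schr\"odinger flows in two and higher dimensions}, arXiv preprint, 2024.

\bibitem{LLOS} A. Lawrie, J. L\"uhrmann, S.-J. Oh, and S. Shahshahani,
\emph{Asymptotic stability of harmonic maps on the hyperbolic plane under the
Schr\"odinger maps evolution}, Comm. Pure Appl. Math. \textbf{76} (2023),
arXiv:1909.06899.

\bibitem{Li1} Z. Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds
with small data in critical Sobolev spaces: energy critical case}, J. Eur. Math.
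Soc. \textbf{25} (2023), arXiv:1811.10924.

\bibitem{Li2} Z. Li, \emph{On global dynamics of Schr\"odinger map flows on
hyperbolic planes near harmonic maps}, Comm. Math. Phys. \textbf{393} (2022).

\bibitem{MRR} F. Merle, P. Rapha\"el, and I. Rodnianski, \emph{Blowup dynamics
for smooth data equivariant solutions to the critical Schr\"odinger map problem},
Invent. Math. \textbf{193} (2013), 249--365.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and
applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{Sm} P. Smith, \emph{Global regularity of critical Schr\"odinger maps:
subthreshold dispersed energy}, arXiv preprint, December 2011.

\bibitem{SW} C. Song and Y. Wang, \emph{Uniqueness of Schr\"odinger flow on
manifolds}, Comm. Anal. Geom. \textbf{26} (2018), arXiv:1711.02315.

\bibitem{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian
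surfaces}, Comment. Math. Helv. \textbf{60} (1985), 558--581.

\bibitem{Ta} T. Tao, \emph{Geometric renormalization of large energy wave maps},
Journ\'ees \'Equations aux d\'eriv\'ees partielles (2004), Exp. No. XI.

\bibitem{TZ} L. Tu and Y. Zhou, \emph{Low-regularity Schr\"odinger map flow on
high-dimensional periodic domains}, arXiv:2606.12926.

\bibitem{ZZ} Z. Zhang and Y. Zhou, \emph{Global well-posedness of non-integrable
hyperbolic-elliptic Ishimori system in the critical Sobolev space},
arXiv:2601.03576.

\end{thebibliography}

\end{document}
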